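\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\opdiv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}

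\begin{document}

\title{A Runge-type global approximation theorem \\ for smooth solutions of the 3d Euler system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the 3d incompressible Euler system has the Runge property in the class of smooth solutions. If the time slices of a compact subset of space-time have connected complement, then every smooth Euler flow defined near this set is a $C^k$-limit, for every $k$, of unforced solutions that are smooth on all of $\R^3\times\R$. The local flow need not be small, analytic or short-lived. Solutions of the initial-boundary value problem can be approximated by flows with compactly supported vorticity and polynomial growth. In general growth cannot be avoided: we give an explicit local flow all of whose good $C^1$-approximations send a fluid particle to infinity in finite time. The proof is a nonlinear version of Runge's pushing of poles. It uses the Stokes drift of rapidly oscillating multipoles, and it depends on quantitative bounds for harmonic approximation.
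\end{abstract}

\tableofcontents

\section{Introduction}

Runge's theorem \cite{Run1885} says that a function holomorphic near a compact set with connected complement is a uniform limit of entire functions. For a partial differential equation, one asks in the same way whether the solutions defined near a compact set $K$ are limits of solutions defined everywhere. There is a rich theory for linear equations. The elliptic case goes back to Lax \cite{Lax1956}, Malgrange \cite{Mal1955} and Browder \cite{Bro1962}, and the parabolic case to Jones \cite{Jon1975} and Enciso--Garc\'{\i}a-Ferrero--Peralta-Salas \cite{EGFPS2019}. R\"uland--Salo \cite{RulSal2019} showed how to bound the size of the approximation in terms of the error.

In fluid mechanics, Higaki--Sueur \cite{HigSue2025} proved a Runge theorem for the nonstationary Stokes system and found that the global solutions must in general grow at spatial infinity; see also \cite{CiaKal2026}. Higaki \cite{Hig2025} treated the initial-boundary value problem, with explicit bounds, and \cite{HigSue2026} deals with the linearized MHD system under remote forcing. All these results rest on superposition.

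This paper concerns the nonlinear Euler system
\begin{equation}\tag{E}\label{eq.E}
    \partial_t v+v\cdot\nabla v+\nabla q=0,\qquad \opdiv v=0,
\end{equation}
for which two kinds of global extension are known. Beltrami fields with constant factor are steady solutions that satisfy a linear equation, and their Runge property is a key to the work of Enciso--Peralta-Salas on knotted vortex lines \cite{EncPer2012}. At the other extreme, Enciso--Pe\~nafiel-Tom\'as--Peralta-Salas \cite{EPTPS2025} extend a smooth local flow exactly by convex integration, but the extension is a weak solution of class $C^\beta$ with $\beta<1/3$. The introduction of \cite{Hig2025} contrasts this flexibility of weak solutions with the rigidity behind Runge theorems. Neither result says whether a general smooth local Euler flow is close to a smooth global one, and we have not found this question answered in the literature.

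The closest results come from control theory. Coron \cite{Cor1996} and Glass \cite{Gla2000} steer a perfect fluid between two given states, and Glass--Horsin \cite{GlaHor2012} use harmonic approximation to move a given set of particles. These constructions send a fast potential flow through the region of interest, so they do not keep the velocity there close to a given one. The results on following a whole trajectory either concern finitely many outputs \cite{GKS2020} or use forces that are not kept away from the observed region \cite{KNRT2025}.

There are three obstacles to a Runge theorem for \eqref{eq.E}. First, smooth solutions can blow up \cite{ABC2026}, so the approximations have to be kept smooth by construction. Second, vorticity is frozen into the fluid and is never dissipated, and the vortex lines about to enter $K$ are attached to those already in it. Third, action at a distance is possible only through harmonic fields, and a harmonic field that is negligible on $K$ but effective next to $K$ is enormous a little further out.

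We show that the Runge theorem nevertheless holds, under the same topological assumption as for the Stokes system. We write $K(t)=\{x~|~(x,t)\in K\}$. The norm of $C^k(K)$ includes derivatives in both space and time.

\begin{theorem}\label{thm.main1}
Let $K\subset\R^3\times\R$ be a compact set such that $\R^3\setminus K(t)$ is connected for every $t$. Let $(v,q)$ be a smooth solution of \eqref{eq.E} in a neighborhood of $K$. Then, for any integer $k\ge0$ and any $\eps>0$, there exists a smooth solution $(u,p)$ of \eqref{eq.E} in $\R^3\times\R$ such that
\begin{equation}\label{approx.main}
    \|v-u\|_{C^k(K)}<\eps .
\end{equation}
\end{theorem}

When no fluid crosses the boundary, the behavior at infinity can be described precisely. The basic example is the initial-boundary value problem in a fixed domain $D$ with $v\cdot n=0$ on $\partial D$.

\begin{theorem}\label{thm.main2}
Let $D_t\subset\R^3$, $0\le t\le T$, be a smooth family of bounded domains with smooth boundary such that $\R^3\setminus\overline{D_t}$ is connected. Set $K=\{(x,t)~|~0\le t\le T,\ x\in\overline{D_t}\}$. Let $(v,q)\in C^\infty(K)$ solve \eqref{eq.E}, and assume that $v\cdot n$ is the normal velocity of $\partial D_t$. Then, for any $k\ge0$ and $\eps>0$, there exists a smooth solution $(u,p)$ of \eqref{eq.E} in $\R^3\times[0,T]$ satisfying \eqref{approx.main} such that $\omega=\curl u$ has compact support and
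\[
    u=\curl(-\Delta)^{-1}\omega+\nabla P,
\]
where $P$ is a harmonic polynomial in $x$ with coefficients in $C^\infty([0,T])$. In particular, $|u(x,t)|\le C\langle x\rangle^N$ for some $C,N>0$.
\end{theorem}

The conclusion of Theorem \ref{thm.main2} is false for general local solutions, and the approximations in Theorem \ref{thm.main1} cannot be required to be bounded.

\begin{theorem}\label{thm.main3}
Let $K=\overline{B_3}\times[0,1]$. There exist a smooth solution $(v,q)$ of \eqref{eq.E} in a neighborhood of $K$ and $\eps_0>0$ with the following property. If $(u,p)$ is a smooth solution of \eqref{eq.E} in $\R^3\times[0,1]$ and $\|v-u\|_{C^1(K)}<\eps_0$, then some particle path of $u$, starting at $t=0$ from a point of $B_3$ where $\curl u\ne0$, goes to infinity by time $t=1$. In particular, $u$ satisfies no bound $|u|\le C\langle x\rangle$, and $\curl u$ does not have compact support.
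\end{theorem}

\begin{remark}\label{rem.main}
\begin{enumerate}[(i)]
\item
The assumption on $K$ in Theorem \ref{thm.main1} cannot be dropped: on a spherical shell, the potential flow $\nabla|x|^{-1}$ has nonzero flux. On the other hand, nothing is assumed about the behavior of $v$ away from $K$. For instance, a solution that blows up at time $T_*$ is, on compact sets before $T_*$, a limit of solutions that stay smooth forever.

\item
Theorem \ref{thm.main2} is a nonlinear counterpart of \cite[Theorem 1.2]{Hig2025}, where the approximation also consists of a polynomially growing part and a part generated by compactly supported data. It covers containers, free-boundary flows and, by following a material domain, any local solution for a short time. Theorem \ref{thm.main3} corresponds to \cite[Theorem B]{HigSue2025}, but its cause is different. The obstruction for the Stokes system is a potential flow. Here it is Helmholtz's law on vortex lines.

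\item
Finite energy is recovered if a remote force is allowed. By Proposition \ref{prop.force}, every local flow is reproduced up to $\eps$ by a smooth finite-energy solution that starts from rest and is driven by a force supported in an arbitrarily small, arbitrarily distant ball.

\item
As with Birkhoff's universal entire function \cite{Bir1929}, there is a single smooth solution of \eqref{eq.E} in $\R^3\times\R$ whose time translates approximate every local solution in Theorem \ref{thm.main1}; see Remark \ref{rem.universal}.

\item
The theorems are qualitative, and we do not estimate the cost of the approximation as $\eps\to0$. We also do not know whether one can take $P=0$ in Theorem \ref{thm.main2}, or whether $C^1$ can be replaced by $C^0$ in Theorem \ref{thm.main3}.
\end{enumerate}
\end{remark}

The proof relaxes the Biot--Savart law. We let the vorticity be transported by its own velocity plus a \emph{drift}, and we regard the places where the drift fails to be a harmonic gradient as its poles. It is not hard to realize $v$ with poles outside $K$. The main point, Proposition \ref{prop.push}, is that these poles can be pushed along any path that avoids $K$. Each step of the pushing combines two facts:
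\begin{itemize}
\item
A drift with poles in a ball can be imitated by the Stokes drift of rapidly oscillating multipoles placed in the concentric ball of half the radius.

\item
With multipoles of order about $n$, this requires amplitudes and frequencies of size at most $e^{Cn}$, whereas the oscillating field at $L$ radii from the center can be made of size $e^{-An}$, with $A\to\infty$ as $L\to\infty$.
\end{itemize}
The second fact keeps the oscillations invisible on $K$. Thus bounds on the cost of linear approximation, in the spirit of \cite{RulSal2019,Hig2025}, are what makes the nonlinear theorem possible.

Several ingredients are borrowed. That fast oscillations produce Lie brackets is classical in control theory \cite{KurJar1988}, underlies the Craik--Leibovich equations \cite{CraLei1976}, and is close to the method of Agrachev--Sarychev \cite{AgrSar2005}. Brackets of harmonic gradients are used for a different purpose in \cite{She2026}. The use of the Kelvin transform to study products of harmonic functions near a point is suggested by the linearized Calder\'on problem \cite{DKSU2009}. Polynomials vanishing to high order at the origin are the incomplete polynomials of Lorentz \cite{Lor1977}, and the transported one-form in Section \ref{sec.prf} is the impulse variable of \cite{Ose1989}.

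Section \ref{sec.drift} proves the approximation result for the vorticity equation with a drift. Section \ref{sec.prf} deduces Theorems \ref{thm.main1} and \ref{thm.main2} from it and proves Theorem \ref{thm.main3}.

\paragraph{Notation}
\begin{itemize}
\item
$B_R(x)$ is the open ball with center $x$ and radius $R$, $B_R=B_R(0)$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. We write $H^s=H^s(\R^3)^3$ and $H^\infty=\bigcap_sH^s$.

\item
$\PP$ is the Helmholtz projection in $\R^3$ and $\cB=\curl(-\Delta)^{-1}$. For $m\in C_0^\infty(\R^3)^3$ we have $\cB\curl m=\PP m$. If $\supp\omega\subset B_R$, then $\|\cB\omega\|_{H^{s+1}}\le C_{R,s}\|\omega\|_{H^s}$ for $s\ge0$.

\item
$[F,G]=F\cdot\nabla G-G\cdot\nabla F$. For divergence-free fields, $[F,G]=\curl(G\times F)$. A smooth divergence-free field $u$ on $\R^3$ solves \eqref{eq.E} with force $f$, for some smooth pressure, if and only if $\partial_t\curl u+[u,\curl u]=\curl f$.

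\item
For a field $m$ regarded as a one-form, $\Phi^*m=(\nabla\Phi)^\top m\circ\Phi$ and $\cL_wm=w\cdot\nabla m+(\nabla w)^\top m$. If $\Phi_t$ is the flow of a divergence-free field $w$, then
\[
    \partial_t(\Phi_t^*m)=\Phi_t^*(\partial_tm+\cL_wm),\qquad \curl\cL_wm=[w,\curl m].
\]

\item
$\cH$ is the space of divergence-free fields in $C^\infty([0,T];H^\infty)$, with the topology given by the norms
\[
    \|F\|_{k,s}=\max_{0\le j\le k}\ \sup_{0\le t\le T}\|\partial_t^jF(t)\|_{H^s}.
\]
If $O$ is relatively open in $\R^3\times[0,T]$, then $C_0^\infty(O)$ consists of the smooth functions on $\R^3\times[0,T]$ with compact support in $O$. The same convention applies to subintervals of $[0,T]$.
\end{itemize}

\section{Global approximation for the vorticity equation with a drift}\label{sec.drift}

Fix $T>0$ and divergence-free fields $\omega_{\rm in}\in C_0^\infty(\R^3)^3$ and $g\in C_0^\infty(\R^3\times[0,T])^3$. Given a drift $V\in\cH$, consider
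\begin{equation}\label{eq.drift}
    \partial_t\omega+[u,\omega]=g,\qquad u=\cB\omega+V,\qquad \omega(0)=\omega_{\rm in}.
\end{equation}
In terms of $w=\cB\omega$, this is the Euler system with additional linear terms:
\[
    \partial_tw+\PP\big((w+V)\cdot\nabla w+(\nabla V)^\top w\big)=\cB g .
\]
The classical energy method \cite[Chapter 3]{MajBer2002} gives a unique maximal smooth solution. Its life span is bounded below in terms of the data and $\|V\|_{0,5}$, and it continues as long as $\|\omega(t)\|_{H^3}$ stays bounded. The field $\omega(t)$ is divergence-free and has compact support.

We call $V$ \emph{regular} if the solution exists on $[0,T]$. In that case we denote it by $\omega[V]$, $u[V]$, and we denote the flow of $u[V]$ by $\Phi[V]$. For a relatively open set $O\subset\R^3\times(0,T]$, the drifts with poles in $O$ are
\[
    \cV(O)=\{\PP a~|~a\in C_0^\infty(O)^3\}.
\]
The aim of this section is the following proposition, whose proof is completed at the end of the section.

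\begin{proposition}\label{prop.push}
Let $K\subset\R^3\times[0,T]$ be a compact set such that $\R^3\setminus K(t)$ is connected for every $t$, and let $Y$ be an open ball disjoint from every $K(t)$. Let $V\in\cV((\R^3\times(0,T])\setminus K)$ be regular. Then, for any $k\ge0$ and $\eps>0$, there exists a regular $V'\in\cV(Y\times(0,T])$ such that
\[
    \|u[V']-u[V]\|_{C^k(K)}+\sup_{\R^3\times[0,T]}|\Phi[V']-\Phi[V]|<\eps .
\]
\end{proposition}

We need two lemmas. The first is a stability estimate whose constant depends on the flow of the reference velocity, but not on its size.

\begin{lemma}[stability]\label{lem.stab}
Let $k\ge0$, $s=k+3$ and $M\ge1$. There exists $C_*=C_*(k,M,T)$ with the following property. Let $U,z,\Omega,r\in\cH$, where $\Omega,r$ are supported in $B_M\times[0,T]$ and
\begin{equation}\label{eq.approx}
    \partial_t\Omega+[U,\Omega]=g+r,\qquad\Omega(0)=\omega_{\rm in}.
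\end{equation}
Let $\Gamma$ be the flow of $U$. Assume that, for some $\Lambda\ge1$ and $0<\delta\le1/C_*$,
\begin{gather*}
    \sup_t\|\Gamma_t-\id\|_{W^{s+2,\infty}}+\|\Omega\|_{0,s+1}\le M,\\
    \|U\|_{k,s+1}+\|\Omega\|_{k,s+1}\le\Lambda,\qquad \|z\|_{k,s+1}+\|r\|_{k,s}\le\delta .
\end{gather*}
Then $V=U-\cB\Omega+z$ is regular, $|\Phi[V]-\Gamma|\le C_*\delta$, and, for $0\le j\le k$ and $0\le t\le T$,
\begin{equation}\label{est.stab}
    \|\partial_t^j(\omega[V]-\Omega)\|_{H^{s-j}}+\|\partial_t^j(u[V]-U)\|_{H^{s+1-j}}\le C_*\Lambda^j\delta .
\end{equation}
\end{lemma}

\begin{proof}
Let $(\omega,u)$ be the maximal solution of \eqref{eq.drift}. Put $\varpi=\omega-\Omega$ and $y=u-U=z+\cB\varpi$. Then
\begin{equation}\label{eq.diff}
    \partial_t\varpi+[U,\varpi]+[y,\Omega+\varpi]=-r,\qquad\varpi(0)=0 .
\end{equation}
For a field $F$, write $\hat F=(\nabla\Gamma_t)^{-1}F\circ\Gamma_t$. This operation preserves brackets and the divergence-free condition. Since $\det\nabla\Gamma_t=1$, it and its inverse are bounded on $H^\sigma$ for $0\le\sigma\le s+1$, with constants depending only on $k$ and $M$. It removes $U$ from \eqref{eq.diff}:
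\[
    \partial_t\hat\varpi+[\hat y,\hat\Omega+\hat\varpi]=-\hat r .
\]
As long as $\|\hat\varpi\|_{H^s}+\|\hat y\|_{L^\infty}\le1$, the support of $\varpi$ stays in $B_{3M+T}$, so that $\|\hat y\|_{H^{s+1}}\le C(\delta+\|\hat\varpi\|_{H^s})$. The usual commutator estimate gives
\[
    \frac{\rm d}{{\rm d}t}\|\hat\varpi\|_{H^s}
    \le C\|\hat y\|_{H^{s+1}}\big(\|\hat\Omega\|_{H^{s+1}}+\|\hat\varpi\|_{H^s}\big)+\|\hat r\|_{H^s}
    \le C\big(\delta+\|\hat\varpi\|_{H^s}\big).
\]
By Gronwall's inequality, $\|\hat\varpi\|_{H^s}+\|\hat y\|_{H^{s+1}}\le C\delta$. For small $\delta$ this closes the bootstrap. Hence $V$ is regular and \eqref{est.stab} holds for $j=0$. The flow $\Phi[V]$ is $\Gamma$ composed with the flow of $\hat y$, which gives the bound on $\Phi[V]-\Gamma$.

Suppose that \eqref{est.stab} holds up to some $j<k$. Apply $\partial_t^j$ to \eqref{eq.diff} and use $\|[F,G]\|_{H^{s-j-1}}\le C\|F\|_{H^{s-j}}\|G\|_{H^{s-j}}$. We obtain $\|\partial_t^{j+1}\varpi\|_{H^{s-j-1}}\le C\Lambda^{j+1}\delta$, and the bound for $\partial_t^{j+1}y$ follows from $y=z+\cB\varpi$.
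\end{proof}

Taking $(U,\Omega,r)=(u[V],\omega[V],0)$ gives \emph{continuous dependence}. If $V$ is regular and $\|V'-V\|_{k,k+4}$ is small, then $V'$ is regular, $u[V']$ is close to $u[V]$ in $C^k$, and $\Phi[V']$ is uniformly close to $\Phi[V]$. If $V_n\to V$ in $\cH$, then $\omega[V_n]\to\omega[V]$ and $u[V_n]\to u[V]$ in $\cH$, and the supports of the $\omega[V_n]$ stay in a fixed ball.

The second lemma is a harmonic Runge theorem with a bound on its cost. Fix a smooth radial function $\eta_1$ that vanishes on $B_{1/2}$ and equals $1$ outside $B_1$, and set $\eta_L(x)=\eta_1(x/L)$. A \emph{multipole of order} $l\ge1$ is a harmonic function $h$ on $\R^3\setminus\{0\}$ that is homogeneous of degree $-l-1$. We put $|h|_*=\max_{|x|=1}|h|$ and
\[
    \cT_Lh=l^{-1}\curl(\eta_L\,x\times\nabla h).
\]
Since $\curl(x\times\nabla h)=l\nabla h$, the divergence-free field $\cT_Lh$ equals $\nabla h$ outside $B_L$. Interior estimates on the ball $B_{|x|/2}(x)$ give $|\nabla^jh(x)|\le C_j|x|^{-j}(2/|x|)^{l+1}|h|_*$. Therefore
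\begin{equation}\label{est.T}
    \|\cT_Lh\|_{H^s}\le C_{s,L}\,(4/L)^l|h|_* .
\end{equation}
Let $\cV_1=\{\PP a~|~a\in C_0^\infty(B_1)^3\}$. Then $\cT_{1/2}h=\PP\big(\cT_{1/2}h-\nabla(\eta_{1/2}h)\big)$ belongs to $\cV_1$.

\begin{lemma}[cancellation of the far field]\label{lem.cancel}
Let $L\ge2$, $A\ge1$ and $L'=(32L)^{A+1}$. For each $n\ge1$ there exist linear maps $\cC,\cR$, defined on smooth divergence-free fields $\omega$ supported in $\overline{B_L}$, with the following properties. The range of $\cC$ is a finite-dimensional subspace of $\cV_1$, the field $\cR\omega$ is divergence-free, $(\cB+\cC-\cR)\omega$ is supported in $\overline{B_{L'}}$, and
\[
    \|\cC\omega\|_{H^s}\le Ce^{n}\|\omega\|_{L^2},\qquad\|\cR\omega\|_{H^s}\le Ce^{-An}\|\omega\|_{L^2}.
\]
The constant $C$ depends only on $s,L,A$.
\end{lemma}

\begin{proof}
Outside $\overline{B_L}$, the field $\cB\omega$ is divergence-free, curl-free and $O(|x|^{-2})$, and it has no flux through spheres. Hence it is the gradient of $h=\sum_{l\ge1}h_l$, where $h_l$ is a multipole of order $l$, and $|h|\le C\|\omega\|_{L^2}$ on $\partial B_{2L}$. Projection onto the spherical harmonics of degree $l$ has norm at most $2l+1$ in $L^\infty$. So $|h_l|_*\le C(4L)^l\|\omega\|_{L^2}$. With $N=\lfloor n/\log(32L)\rfloor$, set
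\[
    \cC\omega=-\sum_{l\le N}\cT_{1/2}h_l,\qquad\cR\omega=\sum_{l>N}\cT_{L'}h_l .
\]
Then $(\cB+\cC-\cR)\omega=0$ outside $B_{L'}$. By \eqref{est.T}, the two operator norms are at most $C(32L)^N\le Ce^n$ and $C(32L)^{-A(N+1)}\le Ce^{-An}$.
\end{proof}

The proof of Proposition \ref{prop.push} has five steps. In the first, we find a convenient class of drifts that generates all drifts with poles in $B_2$.

Let $\iota(x)=x/|x|^2$. Given an orthonormal frame $(\nu_1,\nu_2,\nu_3)$, write $y_j=y\cdot\nu_j$ and $\zeta(y)=y_1+\ii y_2$. For a smooth function $\psi(y_1,y_2)$ on the disk $\{|\zeta|\le4\}$, set
\[
    \beta_\psi=(\partial_1\psi)\nu_2-(\partial_2\psi)\nu_1,
    \qquad
    X_\psi=\curl\curl\big(\eta_{1/2}\,|x|^{-2}\iota^*\beta_\psi\big).
\]
Since $|\iota(x)|\le4$ on the support of $\eta_{1/2}$, this is well defined, and
\begin{equation}\label{est.X}
    \|X_\psi\|_{H^s}\le C_s\|\psi\|_{C^{s+3}(\{|\zeta|\le4\})}.
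\end{equation}
Fix $\chi\in C^\infty([0,1];[0,1])$ with $\chi=0$ on $[0,1/256]$ and $\chi=1$ on $[1/144,1]$. We call $X_\psi$ \emph{elementary} if, in some frame, $\psi=\Pi(y_1,y_2)\,\chi(|\zeta|^2/16)$ for a real polynomial $\Pi$.

\begin{proposition}\label{prop.step1}
Let $a\in C_0^\infty(B_2)^3$ and let $s\ge0$ be an integer. Then $\PP a$ belongs to the closure in $H^s$ of the linear span of $\cV_1$ and the elementary fields.
\end{proposition}

\begin{proof}
Let $Q_0\in H^{-s}$ annihilate this span. By the Hahn--Banach theorem, it suffices to show that $\langle Q_0,\PP a\rangle=0$. Replacing $Q_0$ by $\PP Q_0$, we may assume that $\opdiv Q_0=0$. Then $Q_0=0$ in $B_1$, and it suffices to prove that $Q_0=0$ in $B_3$. Set $Q=\curl\curl Q_0=-\Delta Q_0$.

Let $\psi=\psi(y_1)$ be smooth and vanish for $|y_1|\le1/3$. Then $\psi=\psi\,\chi(|\zeta|^2/16)$ on the disk. Approximating $\psi$ by polynomials and using \eqref{est.X}, we see that $X_\psi$ is a limit of elementary fields. Hence
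\begin{equation}\label{eq.annih}
    \langle Q,\eta_{1/2}|x|^{-2}\iota^*\beta_\psi\rangle=0 .
\end{equation}
The matrix $\nabla\iota$ is $|x|^{-2}$ times a reflection that depends only on $x/|x|$. A change of variables therefore gives $\langle Q,|x|^{-2}\iota^*\beta\rangle=\langle\iota^*Q,\beta\rangle$ for test fields $\beta$ on $\R^3\setminus\{0\}$. The distribution $\iota^*Q$ vanishes for $|y|>1$. So $Q_1=\eta_{1/4}\,\iota^*Q$ is a compactly supported distribution on $\R^3$, and \eqref{eq.annih} reads $\langle Q_1,\beta_\psi\rangle=0$.

Now $\curl(\psi(y_1)\nu_3)=\pm\beta_\psi$ and $\curl(\psi(y_1)\nu_1)=0$. Since the frame is arbitrary, each component of $\curl Q_1$ annihilates $\psi(y\cdot\nu)$ for all unit vectors $\nu$ and all $\psi$ as above. We use Helgason's support theorem \cite[Chapter I, Theorem 2.6]{Hel1999}: if a function in $C_0^\infty(\R^3)$ has zero integral over every plane at distance more than $\rho$ from the origin, then it vanishes outside $\overline{B_\rho}$. Applied to mollifications of $\curl Q_1$, it yields $\curl\iota^*Q=0$ for $|y|>1/3$.

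Pull-back preserves closed one-forms, so $\curl Q=0$ in $B_3\setminus\{0\}$. Moreover, $Q=0$ in $B_1$ and $\opdiv Q=0$. Thus $Q$ is harmonic in $B_3$ and vanishes there by analyticity. It follows that $Q_0$ is harmonic in $B_3$, and it vanishes there for the same reason.
\end{proof}

In the second step, we write elementary fields as Stokes drifts of multipoles of high order. From now on, $I$ is a relatively open subinterval of $(0,T]$ and $n$ is a large integer.

A \emph{profile} is a smooth field $F(x,t,\theta)$, depending on $n$, that is $2\pi$-periodic in $\theta$. Its mean in $\theta$ is denoted by $\bar F$ or $\langle F\rangle$, and $\tilde F=F-\bar F$. We write $\partial_\theta^{-1}F$ for the primitive of $\tilde F$ with zero mean. The notation $F=O(\lambda_n)$ means that
\[
    \sup_{t,\theta}\|\partial_t^i\partial_\theta^jF\|_{H^s}\le C_{i,j,s}\,\lambda_n\qquad\text{for all }i,j,s .
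\]
These constants may depend on anything except $n$. It is only the exponents in $\lambda_n$ that we need to track. The \emph{Stokes drift} of a profile $W$ with zero mean is
\[
    \cS(W)=\tfrac12\big\langle[\partial_\theta^{-1}W,W]\big\rangle .
\]

\begin{proposition}\label{prop.step2}
Let $X=\sum_i\alpha_i(t)X_{\psi_i}(x)$ be a finite sum, where $\alpha_i\in C_0^\infty(I)$ and the $X_{\psi_i}$ are elementary. Let $A\ge1$ and $L_0=4e^{256(A+6)}$. Then there exist a compact set $I'\subset I$, fields $X_n\to X$ in $\cH$, and divergence-free profiles $W,W^\sharp$ with zero mean such that:
\begin{enumerate}[(1)]
\item
$W^\sharp$ is a finite sum of elements of $\cV_1$ multiplied by smooth functions of $(t,\theta)$ that vanish for $t\notin I'$, and $X_n-\cS(W^\sharp)\in\cV(B_1\times I)$.

\item
$W$ vanishes for $(x,t)\notin\overline{B_{L_0}}\times I'$.

\item
$W,W^\sharp=O(e^{4n})$, and $W-W^\sharp$ and $\cS(W)-\cS(W^\sharp)$ are $O(e^{-An})$.
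\end{enumerate}
\end{proposition}

\begin{proof}
The Bernstein polynomials
\[
    b_n(\sigma)=\sum_{j=0}^n\chi(j/n)\binom nj\sigma^j(1-\sigma)^{n-j}
\]
converge to $\chi$ in $C^s([0,1])$ for every $s$; see \cite[Section 1.8]{Lor1953}. They contain only powers $\sigma^j$ with $j>n/256$, and the absolute values of their coefficients sum to at most $\sum_j\binom nj2^{n-j}=3^n$. Define $X_n$ by replacing $\chi$ with $b_n$ in each $\psi_i$. By \eqref{est.X}, $X_n\to X$ in $\cH$.

After this replacement, each $\psi_i$ is a combination of at most $Cn$ monomials $\zeta^l\bar\zeta^{l'}$, with $n/256<l,l'\le n+C$ and with coefficients bounded by $C3^n$. For $\psi=\zeta^l\bar\zeta^{l'}$ one has
\[
    \beta_\psi=\ii\big(\zeta^l\nabla\bar\zeta^{l'}-\bar\zeta^{l'}\nabla\zeta^l\big).
\]
The Kelvin transforms $h=|x|^{-1}\zeta^l\circ\iota$ and $h'=|x|^{-1}\bar\zeta^{l'}\circ\iota$ are multipoles of orders $l,l'$ with $|h|_*=|h'|_*=1$. The terms in which the derivative falls on $|x|^{-1}$ cancel in $h\nabla h'-h'\nabla h$, so that
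\[
    |x|^{-2}\iota^*\beta_\psi=\ii(h\nabla h'-h'\nabla h).
\]
Consequently, for $|x|>1/2$,
\[
    X_\psi=2\ii\curl(\nabla h\times\nabla h')=2\ii[\nabla h',\nabla h].
\]
Separating real and imaginary parts, we obtain
\begin{equation}\label{eq.Xn}
    X_n=\sum_{1\le j\le Cn}\gamma_j(t)[\nabla h_j,\nabla h_j']\qquad\text{for }|x|>1/2 .
\end{equation}
Here $h_j,h_j'$ are real multipoles with orders in $(n/256,n+C]$ and $|h_j|_*,|h_j'|_*\le1$. Each $\gamma_j$ is one of the $\alpha_i$ multiplied by a constant of size at most $C3^n$.

Take $\gamma_0\in C_0^\infty(I)$ equal to $1$ on the supports of the $\alpha_i$, and let $I'=\supp\gamma_0$. Set
\[
    W^\sharp=\sum_j\Big(\gamma_j(t)\cos(j\theta)\,\cT_{1/2}h_j+2j\,\gamma_0(t)\sin(j\theta)\,\cT_{1/2}h_j'\Big),
\]
and define $W$ by the same formula with $\cT_{1/2}-\cT_{L_0}$ in place of $\cT_{1/2}$. Then (2) holds. By the orthogonality of the trigonometric functions,
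\[
    \cS(W^\sharp)=\sum_j\gamma_j(t)[\cT_{1/2}h_j,\cT_{1/2}h_j'].
\]
In view of \eqref{eq.Xn}, the divergence-free field $X_n-\cS(W^\sharp)$ is supported in $\overline{B_{1/2}}\times I'$. It equals its own Helmholtz projection, which proves (1).

By \eqref{est.T}, each norm of $W^\sharp$ is bounded by a polynomial in $n$ times $3^n8^n$, and each norm of $W-W^\sharp$ by a polynomial in $n$ times $3^n(4/L_0)^{n/256}$. Hence $W^\sharp=O(e^{4n})$ and $W-W^\sharp=O(e^{-(A+4)n})$. Since $\cS$ is quadratic, (3) follows.
\end{proof}

In the third step, we construct an approximate solution driven by the oscillating multipoles. The oscillations shake the nearby vorticity, and the far field of this vorticity would have large time derivatives on $K$. We cancel this field at every order by means of Lemma \ref{lem.cancel}.

\begin{proposition}\label{prop.step3}
Let $k\ge0$ and $J=2(k+1)^2+1$. There exist constants $c,L_*>0$, depending only on $k$, such that the following holds with $\tau=e^{-6cn}$. Let $X$ be as in Proposition \ref{prop.step2}, and let $V_0\in\cH$ be such that $V_0+X$ is regular. Then, for all large $n$, there exist $U,z,\Omega,r\in\cH$ satisfying \eqref{eq.approx}, with $\Omega,r$ supported in a ball independent of $n$, such that:
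\begin{enumerate}[(1)]
\item
$U-\cB\Omega+z-V_0\in\cV(B_1\times I)$.

\item
For every $s$ there is a constant $C$, independent of $n$, with
\[
    \|\Omega\|_{0,s}\le C,\quad
    \|U\|_{k,s}+\|\Omega\|_{k,s}\le C\tau^{-2k-2},\quad
    \|z\|_{k,s}+\|r\|_{k,s}\le C\tau^{J-2k-2}.
\]

\item
$U\to u[V_0+X]$ in $C^k\big((\R^3\times[0,T])\setminus(B_{L_*}\times I)\big)$ as $n\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A\ge1$, to be fixed below. Take $L_0,I',X_n,W,W^\sharp$ from Proposition \ref{prop.step2}. For $j\ge1$, put $L_j=(32L_{j-1})^{A+1}$, and let $\cC_j,\cR_j$ be the maps of Lemma \ref{lem.cancel} for $L=L_{j-1}$. Write $S=\cS(W)$ and $\xi=\partial_\theta^{-1}W$. By continuous dependence,
\[
    \omega_0=\omega[V_0+X_n],\qquad u_*=u[V_0+X_n]
\]
exist for large $n$ and are $O(1)$, and $\omega_0$ is supported in a fixed ball. Set $u_0=u_*-S$. We look for
\begin{equation}\label{def.ansatz}
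    \Omega=\sum_{j=0}^J\tau^j\omega_j,\qquad U=\tau^{-1}W+\sum_{j=0}^J\tau^ju_j,
\end{equation}
where the profiles are evaluated at $\theta=t/\tau^2$. For $-2\le j\le J-2$, the coefficient of $\tau^j$ in $r:=\partial_t\Omega+[U,\Omega]-g$ is
\[
    \mathcal{E}_j=\partial_\theta\omega_{j+2}+[W,\omega_{j+1}]+\partial_t\omega_j+\sum_{i=0}^j[u_i,\omega_{j-i}]-\delta_{j0}\,g,
\]
with the convention that $\omega_j=0$ for $j<0$. Clearly $\mathcal{E}_{-2}=0$ and $\bar{\mathcal{E}}_{-1}=0$. For $j\ge0$, the equation $\tilde{\mathcal{E}}_{j-1}=0$ is equivalent to
\begin{equation}\label{def.osc}
\begin{split}
    \tilde\omega_{j+1}&=-[\xi,\bar\omega_j]+G_j,\\
    G_j&=-\partial_\theta^{-1}\Big([W,\tilde\omega_j]+\partial_t\omega_{j-1}+\sum_{i=0}^{j-1}[u_i,\omega_{j-1-i}]\Big).
\end{split}
\end{equation}
In particular $G_0=0$.

If $F$ does not depend on $\theta$, then $[W,[\xi,F]]+[\xi,[W,F]]=\partial_\theta[\xi,[\xi,F]]$ has zero mean. Together with the Jacobi identity, this gives
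\begin{equation}\label{eq.Jacobi}
    -\big\langle[W,[\xi,F]]\big\rangle=[S,F].
\end{equation}
Hence $\bar{\mathcal{E}}_0=\partial_t\omega_0+[u_0+S,\omega_0]-g=0$. For $j\ge1$, we prescribe
\begin{equation}\label{def.uj}
    \bar u_j=\cB\bar\omega_j,\qquad\tilde u_j=(\cB+\cC_j-\cR_j)\tilde\omega_j .
\end{equation}
By \eqref{def.osc} and \eqref{eq.Jacobi}, the equation $\bar{\mathcal{E}}_j=0$ becomes
\begin{equation}\label{def.mean}
    \partial_t\bar\omega_j+[u_*,\bar\omega_j]+[\cB\bar\omega_j,\omega_0]
    =-\big\langle[W,G_j]\big\rangle-\sum_{i=1}^{j-1}\big\langle[u_i,\omega_{j-i}]\big\rangle,
\end{equation}
which we solve with $\bar\omega_j(0)=0$.

These equations define the profiles recursively. Suppose that $\omega_i,u_i$ are known for $i<j$. Then \eqref{def.osc}, with $j-1$ in place of $j$, gives $\tilde\omega_j$. Every term in it contains an oscillating factor, so by induction $\tilde\omega_j$ is supported in $\overline{B_{L_{j-1}}}\times I'$. Thus \eqref{def.uj} defines $\tilde u_j$, and $\tilde u_j$ is supported in $\overline{B_{L_j}}\times I'$.

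The right-hand side of \eqref{def.mean} is now known. It is divergence-free and supported in a fixed ball. The left-hand side is a linear transport operator with a nonlocal term of order zero, and its coefficients $u_*,\omega_0$ are $O(1)$. Therefore $\bar\omega_j$ exists on $[0,T]$, is divergence-free, and is supported in a fixed ball. By the energy estimate, it is $O(\lambda_n)$ whenever the right-hand side is.

We have $W=O(e^{4n})$ and $u_0=O(e^{8n})$. At each stage, the recursion multiplies two earlier profiles or applies an operator of norm at most $Ce^n$. Hence there exists $c\ge8$ such that
\[
    W,\ \omega_j,\ u_j=O(e^{cn}),\qquad0\le j\le J,
\]
and \emph{$c$ depends only on $J$}. The number $A$ affects the implicit constants but not this exponent. We may therefore set
\[
    \tau=e^{-6cn},\qquad A=6cJ,\qquad L_*=L_J+1 .
\]
Then $e^{3cn}=\tau^{-1/2}$ and $e^{-An}=\tau^J$, and $L_*$ depends only on $k$.

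Since $0\notin I'$, we have $\Omega(0)=\omega_{\rm in}$. The terms remaining in $r$ are of order at least $J-1$ in $\tau$ and at most quadratic in the profiles. So $r=O(\tau^{J-2})$ as a profile. Define
\[
    z=\tau^{-1}(W^\sharp-W)+\cS(W)-\cS(W^\sharp)+\sum_{j=1}^J\tau^j\cR_j\tilde\omega_j=O(\tau^{J-1}).
\]
From $u_0=\cB\omega_0+V_0+X_n-S$ and \eqref{def.uj}, we get
\[
    U-\cB\Omega+z-V_0=\tau^{-1}W^\sharp+\big(X_n-\cS(W^\sharp)\big)+\sum_{j=1}^J\tau^j\cC_j\tilde\omega_j .
\]
This proves (1). After the substitution $\theta=t/\tau^2$, each time derivative costs at most a factor $\tau^{-2}$, which gives (2).

Outside $\overline{B_{L_J}}\times I'$, the fields $W$, $S$ and $\tilde u_j$ vanish. There $U=u_*+\sum_{j\ge1}\tau^j\bar u_j$, which does not involve $\theta$. The sum is $O(\tau^{1/2})$ and $u_*\to u[V_0+X]$ in $\cH$. This proves (3).
\end{proof}

In the fourth step, we show that the flow of $U$ stays bounded, although $U$ does not.

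\begin{proposition}\label{prop.step4}
Let $\Gamma$ be the flow of the field $U$ in Proposition \ref{prop.step3}. For every $s$, the quantity $\sup_t\|\Gamma_t-\id\|_{W^{s,\infty}}$ is bounded as $n\to\infty$. Moreover, $\Gamma\to\Phi[V_0+X]$ uniformly.
\end{proposition}

\begin{proof}
In this proof, $O(\cdot)$ refers to the norms of $W^{s,\infty}(\R^3)$, uniformly in $t$. Since $\langle\partial_\theta(\xi\cdot\nabla\xi)\rangle=0$, we have $\langle\xi\cdot\nabla W\rangle=S$. Set
\[
    \Theta_t=\id+\tau\xi+\tau^2\partial_\theta^{-1}(\xi\cdot\nabla W),\qquad\theta=t/\tau^2 .
\]
Then $\Theta_0=\id$ and $\Theta_t-\id=O(\tau e^{cn})$, so $\Theta_t$ is a diffeomorphism for large $n$. Differentiation and Taylor's formula give
\begin{align*}
    \frac{\rm d}{{\rm d}t}\Theta_t&=\tau^{-1}W+\xi\cdot\nabla W-S+O(\tau e^{3cn}),\\
    U\circ\Theta_t&=\tau^{-1}W+\xi\cdot\nabla W+u_0+O(\tau e^{3cn}).
\end{align*}
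It follows that $\Theta_t^{-1}\circ\Gamma_t$ is the flow of
\[
    (\nabla\Theta_t)^{-1}\Big(U\circ\Theta_t-\frac{\rm d}{{\rm d}t}\Theta_t\Big)=u_*+O(\tau^{1/2}).
\]
This field is bounded in every $W^{s,\infty}$ and converges uniformly to $u[V_0+X]$. Both assertions follow from the standard estimates for ordinary differential equations.
\end{proof}

In the fifth step, we halve the radius of a ball containing poles.

\begin{proposition}\label{prop.step5}
Let $k\ge0$, and let $L_*=L_*(k)$ be as in Proposition \ref{prop.step3}. Let $x_0\in\R^3$ and $\rho>0$. Suppose that $V_0\in\cH$, $V_1\in\cV(B_{2\rho}(x_0)\times I)$, and $V_0+V_1$ is regular. Then, for any $\eps>0$, there exists $V_1'\in\cV(B_\rho(x_0)\times I)$ such that $V_0+V_1'$ is regular and
\[
    \|u[V_0+V_1']-u[V_0+V_1]\|_{C^k(E)}+\sup|\Phi[V_0+V_1']-\Phi[V_0+V_1]|<\eps,
\]
where $E=(\R^3\times[0,T])\setminus(B_{L_*\rho}(x_0)\times I)$.
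\end{proposition}

\begin{proof}
The form of \eqref{eq.drift} is preserved by the change of variables $x=x_0+\rho x'$, $u=\rho u'$, $V=\rho V'$. So we may assume that $x_0=0$ and $\rho=1$.

Write $V_1=\PP a$, and approximate $a$ by finite sums of products $\alpha(t)a'(x)$ with $\alpha\in C_0^\infty(I)$ and $a'\in C_0^\infty(B_2)^3$. By Proposition \ref{prop.step1}, $V_1$ is arbitrarily close in the norm $\|\cdot\|_{k,k+4}$ to a drift $V_2+X$, where $V_2\in\cV(B_1\times I)$ and $X$ is as in Proposition \ref{prop.step2}. By continuous dependence, we may replace $V_1$ by $V_2+X$. Absorbing $V_2$ in $V_0$, we are reduced to the case where $X$ takes the place of $V_1$.

Take $U,z,\Omega,r$ from Proposition \ref{prop.step3}. By Proposition \ref{prop.step4}, Lemma \ref{lem.stab} applies for large $n$, with $M$ independent of $n$ and
\[
    \Lambda=C\tau^{-2k-2},\qquad\delta=C\tau^{J-2k-2},\qquad\Lambda^k\delta=C\tau^{J-2(k+1)^2}=C\tau .
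\]
Hence $V=U-\cB\Omega+z$ is regular, and $V_1':=V-V_0$ belongs to $\cV(B_1\times I)$. By \eqref{est.stab} and the Sobolev embedding, $u[V]-U\to0$ in $C^k(\R^3\times[0,T])$. Also $\Phi[V]-\Gamma\to0$ uniformly. The conclusion follows from Proposition \ref{prop.step3} (3) and Proposition \ref{prop.step4}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.push}]
Write $V=\PP a$ with $a\in C_0^\infty((\R^3\times(0,T])\setminus K)^3$. Let $(x,t)\in\supp a$, and join $x$ to the center of $Y$ by a path in $\R^3\setminus K(t)$. Since $K$ is compact, there exist $\rho>0$, smaller than the radius of $Y$, and an interval $I\ni t$ such that $B_{L_*\rho}(x')\times I$ is disjoint from $K$ for every $x'$ on the path. Choose points $x=x_0,x_1,\dots,x_N$ on the path, ending at the center of $Y$, with $|x_{i+1}-x_i|\le\rho$.

Finitely many of the sets $B_\rho(x)\times I$ cover $\supp a$. A partition of unity writes $V$ as a finite sum of drifts, each with poles in one of these sets. We treat the summands one after another, regarding the sum of the others as $V_0$. Since $B_\rho(x_i)\subset B_{2\rho}(x_{i+1})$, Proposition \ref{prop.step5} moves the poles of the current summand from $B_\rho(x_i)\times I$ to $B_\rho(x_{i+1})\times I$. The total drift remains regular, and the changes in the velocity in $C^k(K)$ and in the flow are as small as we wish.

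Because $L_*$ depends only on $k$, all the chains of balls can be fixed in advance. After finitely many moves, all poles lie in $Y\times(0,T]$.
\end{proof}

\section{Proof of theorems}\label{sec.prf}

We pass from Proposition \ref{prop.push} to Theorems \ref{thm.main1} and \ref{thm.main2} as follows.
\begin{enumerate}[Step 1.]
\item
We disregard the Biot--Savart law outside $K$. We extend $v$ and its vorticity so that the vorticity is transported by the velocity, except for a source in a distant ball $Y$. The defect in the Biot--Savart law is a drift with poles outside $K$.

\item
Proposition \ref{prop.push} moves these poles into $Y$, where they act as a force.

\item
We send $Y$ to infinity. For Theorem \ref{thm.main1} this is done by exhaustion. For Theorem \ref{thm.main2} no source is needed in Step 1, and a Taylor expansion suffices.
\end{enumerate}

We will use the Bogovskii operator \cite[Theorem 2.4]{BorSoh1990}. On a bounded domain $G$ with smooth boundary, it is a linear right inverse of the divergence that is bounded from $\{h\in H_0^j(G)~|~\int h=0\}$ to $H_0^{j+1}(G)^3$ for every $j\ge0$. Thus a smooth function on $\R^3$ with zero integral and support in $\overline G$ is the divergence of a smooth field supported in $\overline G$, with smooth dependence on parameters.

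\begin{lemma}\label{lem.kinematic}
Let $K\subset\R^3\times(0,T)$ and $(v,q)$ satisfy the assumptions of Theorem \ref{thm.main1}. Let $Y$ be an open ball disjoint from every $K(t)$. Then there exist fields $w,m,f$ and a function $\pi$, all of class $C_0^\infty(\R^3\times(0,T])$, such that
\[
    \opdiv w=0,\qquad\partial_tm+\cL_wm=f,\qquad\supp f\subset Y\times(0,T),
\]
and such that $w=v$ and $m=v+\nabla\pi$ near $K$.
\end{lemma}

\begin{proof}
We first extend $v$. Let $\phi\in C_0^\infty(\R^3\times(0,T))$ equal $1$ near $K$ and be supported in the domain of $(v,q)$. The function $h=\opdiv(\phi v)$ vanishes near $K$ and has zero integral at each time. For each $t_0$, connectedness provides a smooth bounded domain $G$ with $(\supp h)(t_0)\subset G$ and $\overline G\cap K(t_0)=\emptyset$. Both properties persist for $t$ near $t_0$. A partition of unity in time and the Bogovskii operators of these domains give $b\in C_0^\infty((\R^3\times(0,T))\setminus K)^3$ with $\opdiv b=h$. Then $w_0=\phi v-b$ is divergence-free and equals $v$ near $K$.

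Define $\pi$ and $m_0$ by
\[
    \partial_t\pi+w_0\cdot\nabla\pi=\phi q-\tfrac12|w_0|^2,\qquad\pi(0)=0,\qquad m_0=w_0+\nabla\pi .
\]
Since $\cL_{w_0}\nabla\pi=\nabla(w_0\cdot\nabla\pi)$, we have
\begin{equation}\label{eq.impulse}
    \partial_tm_0+\cL_{w_0}m_0=\partial_tw_0+w_0\cdot\nabla w_0+\nabla(\phi q)=:f_0 .
\end{equation}
The field $f_0$ has compact support in $(\R^3\times(0,T))\setminus K$. Let $\Phi_t$ be the flow of $w_0$, and put $F=\Phi_t^*f_0$ and $K'=\{(y,t)~|~(\Phi_t(y),t)\in K\}$. Then $F$ vanishes near $K'$ and $\Phi_t^*m_0=\int_0^tF\dd s$.

It remains to move the force into $Y$. We do so by carrying small portions of fluid to $Y$ and back, one at a time. Let $(y,t)\in\supp F$, and join $\Phi_t(y)$ to the center of $Y$ by a polygonal path in $\R^3\setminus K(t)$. A point can be moved along a segment with direction $\nu$ by the flow of $\frac12\curl(\phi_1\,\nu\times x)$, where $\phi_1$ is a cut-off equal to $1$ near the segment. So there is a smooth family $\Psi_\sigma$, $0\le\sigma\le1$, of volume-preserving diffeomorphisms with $\Psi_0=\id$ and $\Psi_1(\Phi_t(y))\in Y$, all equal to the identity outside a compact set $Z\subset\R^3\setminus K(t)$. By continuity, there exist a ball $\Delta\ni y$ and an open interval $I\ni t$ with $\overline I\subset(0,T)$ such that
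\[
    (\overline\Delta\times\overline I)\cap K'=\emptyset,\qquad
    (Z\times\overline I)\cap K=\emptyset,\qquad
    \Psi_1(\Phi_s(\overline\Delta))\subset Y\quad\text{for }s\in\overline I .
\]
Cover $\supp F$ by finitely many such sets $\Delta_j\times I_j$, with associated families $\Psi^j_\sigma$. Write $F=\sum_jF_j$ with $F_j\in C_0^\infty(\Delta_j\times I_j)^3$. Choose pairwise disjoint nonempty open intervals $I_j'\subset I_j$ and functions $\vartheta_j,\sigma_j\in C_0^\infty(I_j')$ with $\int\vartheta_j=1$, $0\le\sigma_j\le1$, and $\sigma_j=1$ on $\supp\vartheta_j$. Set
\[
    F'(y,t)=\sum_j\vartheta_j(t)\int_0^TF_j(y,s)\dd s,
    \qquad
    \Phi'_t=
    \begin{cases}
    \Psi^j_{\sigma_j(t)}\circ\Phi_t&\text{if }t\in I_j',\\
    \Phi_t&\text{if }t\notin\bigcup_jI_j',
    \end{cases}
\]
and define $w,m,f$ by
\[
    \partial_t\Phi'_t=w\circ\Phi'_t,\qquad(\Phi'_t)^*m=\int_0^tF'\dd s,\qquad(\Phi'_t)^*f=F'.
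\]
Then $\opdiv w=0$ and $\partial_tm+\cL_wm=f$. For $t\in\supp\vartheta_j$ we have $\Phi'_t(\overline{\Delta_j})\subset Y$, so $f$ is supported in $Y\times(0,T)$. Finally, $\int_0^t(F'-F)\dd s$ vanishes outside $\bigcup_j\Delta_j\times I_j$, and $\Phi'=\Phi$ near $K'$. Therefore $w=w_0$ and $m=m_0$ near $K$.
\end{proof}

\begin{proposition}\label{prop.force}
Let $K$, $(v,q)$ and $Y$ be as in Lemma \ref{lem.kinematic}. For any $k\ge0$ and $\eps>0$, there exist $f'\in C_0^\infty(Y\times(0,T])^3$, $u\in\cH$ and a smooth function $p$ such that
\[
    \partial_tu+u\cdot\nabla u+\nabla p=f'\quad\text{in }\R^3\times[0,T],\qquad u(0)=0,\qquad\|v-u\|_{C^k(K)}<\eps .
\]
\end{proposition}

\begin{proof}
Take $w,m,f,\pi$ from Lemma \ref{lem.kinematic}. The field $a=w-m+\nabla\pi$ vanishes near $K$ and near $t=0$, and $w=\cB\curl m+\PP a$. Hence $\curl m$ solves \eqref{eq.drift} with $g=\curl f$, $\omega_{\rm in}=0$ and $V=\PP a$. In other words, $V$ is regular and $u[V]=w$.

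Proposition \ref{prop.push} gives $a'\in C_0^\infty(Y\times(0,T])^3$ such that $u=u[\PP a']$ satisfies the required estimate. Clearly $u(0)=0$. Since $\curl u=\omega[\PP a']+\curl a'$, we have
\[
    \partial_t\curl u+[u,\curl u]=\curl f',\qquad f'=f+\partial_ta'+(\curl a')\times u,
\]
and $f'$ is supported in $Y\times(0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main1}]
Let $K_0=K$, and let $K_j=\overline{B_{R+j}}\times[-R-j,R+j]$ for $j\ge1$, where $R$ is so large that $K\subset K_1$. We construct smooth solutions $u^j$ of \eqref{eq.E} near $K_j$, starting with $u^0=v$.

Given $u^j$, apply Proposition \ref{prop.force} to $K_j$. Use a time interval that contains $[-R-j-1,R+j+1]$ in its interior, and a ball $Y$ at positive distance from $B_{R+j+1}$. The force then vanishes near $K_{j+1}$. We obtain a solution $u^{j+1}$ of \eqref{eq.E} near $K_{j+1}$ with
\[
    \|u^{j+1}-u^j\|_{C^{k+j}(K_j)}<2^{-j-1}\eps .
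\]
The sequence converges with all derivatives, uniformly on compact sets, to a divergence-free field $u\in C^\infty(\R^3\times\R)^3$ that satisfies \eqref{approx.main}. The limit solves the vorticity equation, so it solves \eqref{eq.E} with a smooth pressure.
\end{proof}

\begin{remark}\label{rem.universal}
The smooth solutions of \eqref{eq.E} in $\R^3\times\R$ form a separable space for the local $C^\infty$ topology. Let $(v_j)$ be a dense sequence in which each term is repeated infinitely often. At the $j$-th stage of the above induction, add to $K_j$ a translate of $\overline{B_j}\times[-j,j]$ that lies at later times, and prescribe there the corresponding time translate of $v_j$. Then choose the next cylinder $K_{j+1}$ large enough to contain both sets. The time translates of the limit are dense in the space of global solutions. By Theorem \ref{thm.main1}, they approximate every local solution.
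\end{remark}

\begin{proof}[Proof of Theorem \ref{thm.main2}]
Extend $v,q$ to $v',q'\in C_0^\infty(B_{R_0}\times[0,T])$ for a large $R_0$ with $K\subset B_{R_0}\times[0,T]$. By the boundary condition, the flow $\Psi_t$ of $v'$ maps $\overline{D_0}$ onto $\overline{D_t}$. The function $(\det\nabla\Psi_t)(\opdiv v')\circ\Psi_t$ has zero integral and is supported in the closure of the domain $G=B_{R_0}\setminus\overline{D_0}$. Write it as $\opdiv b_0$ with $b_0$ smooth and supported in $\overline G$. Define $b$ by
\[
    b\circ\Psi_t=(\det\nabla\Psi_t)^{-1}(\nabla\Psi_t)\,b_0 .
\]
Then $\opdiv b=\opdiv v'$ and $b=0$ on $K$. So $w=v'-b$ is a compactly supported divergence-free extension of $v$.

Let $\pi$ and $m$ solve
\[
    \partial_t\pi+w\cdot\nabla\pi=q'-\tfrac12|w|^2,\quad\pi(0)=0,
    \qquad
    \partial_tm+\cL_wm=0,\quad m(0)=w(0).
\]
The set $K$ is a union of particle paths of $w$. By the computation in \eqref{eq.impulse}, $w+\nabla\pi$ satisfies on $K$ the same equation and initial condition as $m$. Hence $a=w+\nabla\pi-m$ vanishes on $K$. Since $K$ is the closure of its interior, all derivatives of $a$ vanish on $K$ too. As before, $\curl m$ solves \eqref{eq.drift}, now with $g=0$, $\omega_{\rm in}=\curl w(0)$ and $V=\PP a$, and $u[V]=w$.

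We make two adjustments in order to apply Proposition \ref{prop.push}. First, extend $a$ smoothly to negative times, keeping its support compact. As $a$ is flat on $K$, it is a limit, with all derivatives, of fields vanishing near $K$. By continuous dependence, we may assume that $a$ vanishes near $K$, at the price of an error less than $\eps/3$ in $C^k(K)$.

Second, for a small $t_0>0$, multiply $a$ by a cut-off in time, with values in $[0,1]$, that equals $1$ for $t\ge0$ and vanishes near $t=-t_0$. This does not increase $\sup_t\|\PP a(t)\|_{H^5}$. So, if $t_0$ is small enough, the solution of \eqref{eq.drift} can be continued backward from $t=0$ to $t=-t_0$. We now work on $[-t_0,T]$, with the value at $t=-t_0$ as initial vorticity.

Choose $R$ such that $B_R$ contains every $K(t)$ and every $\supp\omega[V](t)$. Let $Y$ be a ball outside $B_{R+4}$. Proposition \ref{prop.push} gives a regular drift $V'$ with poles in $Y$ such that $\|u[V']-u[V]\|_{C^k(K)}<\eps/3$ and $|\Phi[V']-\Phi[V]|<1$. Since $g=0$, the support of the vorticity is carried by the flow. Thus $\omega[V']$ is supported in $B_{R+1}$.

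In $B_{R+4}$ we have $V'=\nabla h$, where $h$ is harmonic in $x$ and smooth in $(x,t)$. Its Taylor polynomials $P_N$ in $x$ at the origin are harmonic, and they converge to $h$ on $\overline{B_{R+3}}\times[-t_0,T]$ with all derivatives. Take $\phi\in C_0^\infty(B_{R+3})$ equal to $1$ on $B_{R+2}$, and set
\[
    V_N=V'+\curl\bigg(\phi(x)\int_0^1\sigma\,\big(\nabla P_N-\nabla h\big)(\sigma x,t)\times x\dd\sigma\bigg).
\]
By the Poincar\'e formula, $V_N=\nabla P_N$ in $B_{R+2}$. Moreover, $V_N\to V'$ in $\cH$. For large $N$, therefore, $V_N$ is regular, $\omega=\omega[V_N]$ is supported in $B_{R+2}$, and $\|u[V_N]-u[V']\|_{C^k(K)}<\eps/3$.

The field $u=\cB\omega+\nabla P_N$ has curl $\omega$ and agrees with $u[V_N]$ in $B_{R+2}$. Hence it satisfies \eqref{approx.main}, and $\partial_t\omega+[u,\omega]=0$ in all of $\R^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main3}]
In the example, a closed vortex line partly leaves the ball and comes back with a different period. Choose smooth functions $\beta,\sigma,\gamma$ on $\R$ such that:
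\begin{itemize}
\item $0\le\beta\le7/2$, $\beta(0)=\beta(1)=0$, and $\beta=7/2$ on $[1/3,2/3]$;
\item $\sigma=0$ on $(-\infty,1/3]$ and $\sigma=1$ on $[2/3,\infty)$;
\item $\gamma=0$ on $(-\infty,0]$ and $\gamma>0$ on $(0,\infty)$.
\end{itemize}
With $y=(x_1-\beta(t),x_2)$, set
\[
    v=\Big(\beta'(t),\ 0,\ \tfrac12(|y|^2-1)\big(1+\sigma(t)\gamma(y_1)\big)\Big),\qquad q=-\beta''(t)\,x_1 .
\]
Then $\opdiv v=0$ and
\[
    \partial_tv+v\cdot\nabla v+\nabla q=\Big(0,\ 0,\ \tfrac12(|y|^2-1)\sigma'(t)\gamma(y_1)\Big).
\]
The right-hand side vanishes for $x_1<7/2$. So $(v,q)$ solves \eqref{eq.E} near $K$.

The particle path of $v$ starting at $x_*=(-1,0,0)$ is $t\mapsto(\beta(t)-1,0,0)$. It stays in $\overline{B_{5/2}}$ and returns to $x_*$ at $t=1$. On the circle $\{x_1^2+x_2^2=1,\ x_3=0\}$, we have
\[
    \curl v(x,0)=(x_2,-x_1,0),\qquad\curl v(x,1)=(1+\gamma(x_1))(x_2,-x_1,0).
\]
The circle is thus a closed vortex line at both times. Its period is $2\pi$ at $t=0$, while at $t=1$ it is
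\[
    \int_0^{2\pi}\frac{{\rm d}\varphi}{1+\gamma(\cos\varphi)}\in(\pi,2\pi).
\]
Consequently, the integral curve of $\curl v(\cdot,1)$ starting at $x_*$ reaches a point $x_{**}\ne x_*$ at the parameter value $2\pi$.

Suppose that the theorem fails for this $v$. Then there exist smooth solutions $u_n$ in $\R^3\times[0,1]$ with $u_n\to v$ in $C^1(K)$, for which every particle path starting in $B_3$ at a point of nonzero vorticity exists on $[0,1]$. Let $\Phi^n$ be the time-one map of $u_n$, which is smooth on an open set containing these points. Let $c_n$ be the integral curve of $\curl u_n(\cdot,0)$ with $c_n(0)=x_*$.

The fields $u_n$ and $\curl u_n$ converge uniformly on $K$ to Lipschitz fields. So Gronwall's inequality applies to their integral curves near those of the limits. It shows that, for large $n$, the curve $c_n([0,2\pi])$ lies in $B_3$ and consists of points of nonzero vorticity, and that $c_n(2\pi)\to x_*$. Applied along the particle path of $x_*$, it then gives
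\begin{equation}\label{eq.ends}
    \Phi^n(c_n(0))\to x_*,\qquad\Phi^n(c_n(2\pi))\to x_* .
\end{equation}
On the other hand, Cauchy's formula
\[
    \curl u_n(\Phi^n(x),1)=\nabla\Phi^n(x)\curl u_n(x,0)
\]
shows that $\Phi^n\circ c_n$ is an integral curve of $\curl u_n(\cdot,1)$. Its starting point tends to $x_*$, so its end point $\Phi^n(c_n(2\pi))$ tends to $x_{**}$. This contradicts \eqref{eq.ends}.

The last assertions of the theorem follow. A bound $|u|\le C\langle x\rangle$ prevents escape in finite time, and a particle with nonzero vorticity remains in the support of $\curl u$.
\end{proof}

\end{document}
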